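\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\rev}{{\mathrm{rev}}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\Vect}{{\mathrm{Vec}}}
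\newcommand{\sVect}{{\mathrm{sVec}}}
\def\hs{\hfill \square}

\begin{document}

\title{\'Etale algebras and density of braid group representations
from fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Contents} \vskip.2in

Introduction

1. The invariant problem

2. Fusion category representations of braid groups

3. Duality of regular sectors

4. Closed images of regular sectors

5. Finite images and universality

6. Colored Jones representations

\vskip.2in

\centerline{\bf Introduction}
\vskip.1in

An object $X$ of a braided fusion category determines a representation
$\rho_n$ of the braid group $B_n$ on each of the spaces
$V_n(Y)=\Hom(Y,X^{\otimes n})$, $Y$ simple. When $X$ is the fundamental
object of the $SU(2)$ theory at an $r$-th root of unity, these are the Jones
representations. Freedman, Larsen and Wang [FLW] proved that their closed
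image contains $\prod_Y SU(V_n(Y))$ if $r\ge5$, $r\ne6$ and $n\ge3$ ($n\ge5$
if $r=10$). As a result these anyons are universal for quantum computation.
Kuperberg [Ku] extended the theorem to non-unitary parameters in the Zariski
topology, and Larsen, Rowell and Wang [LRW] treated the BMW algebras. For
mapping class groups in the $SO(3)$ theory see [LW][DGS]. All this work
concerns particular families. For a general $X$ a braid generator may have
any number of eigenvalues, and there is no skein theory with which to
decompose $V_n(Y)$. We show that these difficulties disappear when the number
of strands is large.

Recall from [ENO2] that a fusion category is {\it weakly group-theoretical} if
it is Morita equivalent to a nilpotent one. Such a category is {\it weakly
integral}: $\FP(Y)^2\in\Z$ for every simple $Y$.

\vskip.1in
\noindent{\bf Theorem 0.1.} {\it Let $X$ be a nonzero object of a braided
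fusion category, and let $\cC$ be the fusion subcategory which it generates.

(1) The groups $\rho_n(B_n)$ are finite for all $n$ if and only if $\cC$ is
weakly group-theoretical.

(2) If $\cC$ is unitary and not weakly group-theoretical, then $X$ is
universal for quantum computation by braiding. In particular this holds for
every simple object of a unitary braided fusion category with
$\FP(X)^2\notin\Z$.}
\vskip.1in

Universality means that qubits can be encoded in blocks of strands so that
braids approximate every two-qubit gate (Definition 3). The ``if'' part of (1)
is a theorem of Green and Nikshych [GN]. The property F conjecture of Naidu
and Rowell [NR] predicts that all the images are finite exactly when $\cC$ is
weakly integral, and universality is expected in the remaining cases [RW].
Recently Li and Ruan [LR], and Asher, Berean-Dutcher, Cordova, Parra-Martinez
and Tuddenham [ABCPT], proved that finiteness implies weak integrality for
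pivotal categories, under a positivity and a non-degeneracy hypothesis
respectively. Part (1) needs no such hypothesis and reaches a stronger
conclusion. Part (2) passes from an infinite image to a universal one.

We do not prove the other half of the property F conjecture. By part (1),
applied to Drinfeld centers, it is equivalent to the assertion that every
weakly integral fusion category is weakly group-theoretical. Whether that is
so is Question 2 of [ENO2].

Behind Theorem 0.1 is a density theorem for {\it quasi-simple} pairs $(\cC,X)$
(Definition 2). These include every simple object $X$ of a unitary quantum
group category, of any Lie type and any level other than $2$, provided that
$X$ is fixed by no nontrivial invertible object and generates a category $\cC$
which is not weakly integral. Some constituents of $V_n(Y)$ may come from a
category of local modules over an \'etale algebra. We call the others
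{\it regular sectors}.

\vskip.1in
\noindent{\bf Theorem 0.2.} {\it Let $(\cC,X)$ be quasi-simple and $n$
sufficiently large. The Zariski closure of $[B_n,B_n]$, acting on all the
regular sectors, is a product of groups $SL(W)$, $SO(W)$ and $Sp(W)$, with one
factor for each regular sector $W$ up to duality. If the M\"uger center of
$\cC$ is $\Vect$ or $\sVect$, the other constituents make up an exponentially
small fraction of $V_n(Y)$.}
\vskip.1in

Theorem 4.1 also gives criteria for irreducibility and for all the factors to
be special linear. For $SU(2)$ they settle every color. Let $X_j$, $0\le j\le
r-2$, be the simple object of spin $j/2$ at level $r-2$.

\vskip.1in
\noindent{\bf Theorem 0.3.} {\it Let $r\ge5$, $r\ne6$, $0<j<r-2$ and $X=X_j$.
For all sufficiently large $n$, the closed image of $B_n$ contains
$\prod_YSU(V_n(Y))$ if and only if $2j\ne r-2$ and $(r,j)$ is not in the
following table.}
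$$\begin{array}{c|c|c|c|c|c}
r&8&10&12&18&30\\ \hline
j&2,4&2,6&3,4,6,7&4,6,10,12&6,10,12,16,18,22
\end{array}$$

The case $j=1$ is the theorem of [FLW]. That theorem also gives the exact
range of $n$, whereas our lower bound for $n$ is not effective.

These results follow from the solution of a general invariant problem: for
large $n$, every braid-invariant morphism out of a tensor power $Z^{\otimes
n}$ is accounted for by \'etale algebras (Theorem 1.1). We apply this to
products of copies of $\cC$ and its reverse in order to compute the moments of
the closed image. Density then follows from Guralnick and Tiep's proof of
Larsen's conjecture [GT], which uses the classification of finite simple
groups. Theorem 1.1 is modeled on the Conway--Parker theorem on braid orbits
(see [FV]), and the algebra in its proof is an analogue of the ring of
components of [EVW]. Theorem 0.2 is similar in spirit to the full monodromy
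theorem of Roberts and Venkatesh [RV] for Hurwitz spaces. The comparison of
factorial with exponential growth in Lemma 1.2 goes back to Deligne [De].

\section{The invariant problem}

All categories are over $\C$. We write $c$ for a braiding, $\cB^\rev$ for
$\cB$ with the reverse braiding, and $\cZ(\cM)$ for the Drinfeld center of
$\cM$. An algebra $A$ in a braided fusion category $\cB$ is {\it connected
\'etale} if it is commutative and separable and $\Hom(\one,A)=\C$. We use the
following standard facts [DMNO][DNO].

\smallskip
(E1) The $A$-modules form a fusion category $\cB_A$. The functor $F(U)=U\otimes
A$ is a tensor functor, and it lifts to a braided functor $\cB\to\cZ(\cB_A)$.
We have $\Hom(FU,FU')=\Hom(U,U'\otimes A)$.

(E2) The local modules form a fusion subcategory $\cB_A^0$, with a braiding
induced by $c$. Its inclusion lifts to a braided functor
$(\cB_A^0)^\rev\to\cZ(\cB_A)$ whose image centralizes $F(\cB)$. The module
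$F(U)$ is local if and only if $U$ centralizes $A$.

(E3) If $\cB_1\subset\cB$ is a fusion subcategory, the largest subobject $A_1$
of $A$ lying in $\cB_1$ is connected \'etale, and $(\cB_1)_{A_1}$ is equivalent
to the fusion subcategory of $\cB_A$ generated by $F(\cB_1)$.

(E4) There are finitely many connected \'etale algebras in $\cB$ up to
isomorphism, as there are finitely many indecomposable module categories
[ENO1].

\smallskip
For $Z\in\cB$, let $Z^A$ be the largest local summand of $F(Z)$. The natural
map $Z\to Z^A$ induces a $B_n$-equivariant morphism
$$\pi_A^n:Z^{\otimes n}\longrightarrow (Z^A)^{\otimes_A n}.$$
If $A_1\subset A$ is an \'etale subalgebra, then $\pi_A^n$ factors through
$\pi_{A_1}^n$, since a local $A$-module is a local $A_1$-module.

\begin{thm}\label{invariants}
Let $Z$ be an object of a braided fusion category $\cB$. There is an $n_0$ with
the following property. Suppose $n\ge n_0$, $\chi\in\C^\times$, and
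$\varphi:Z^{\otimes n}\to Y$ satisfies $\varphi\circ\rho_n(\sigma_i)=\chi\varphi$
for all $i$. Then $\varphi$ is a finite sum of morphisms, each of which factors
through $\pi_A^n$ for some connected \'etale algebra $A$ such that $Z\otimes A$
has an invertible summand in $\cB_A$.

If $\chi=1$, we may require $\Hom(Z,A)\ne0$, and for fixed $Y$ the dimension of
the space of such $\varphi$ is bounded by a polynomial in $n$.
\end{thm}

We need one structural result. By [CSZ, Theorem 7.1], an algebra in a fusion
category with no nonzero nilpotent ideal is a finite product of simple
algebras, and its module category is semisimple. It is therefore separable
[DMNO]. Thus every algebra $T$ in $\cB$ has a largest nilpotent ideal $J$, and
$T/J$ is separable.

In the next two lemmas $R=\bigoplus_{n\ge0}R_n$ is a commutative graded algebra
with $R_n\in\cB$ and $R_0=\one$, generated by $R_1$. Its multiplication $\mu$
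satisfies $\mu\circ c=\mu$, so one-sided ideals are two-sided. We begin with a
form of the Nullstellensatz.

\begin{lemma}\label{null}
If $R_n\ne0$ for all $n$, then $\Hom(\one,R_n)\ne0$ for some $n>0$.
\end{lemma}

{\bf Proof:} Each $R_n$ has finite length. So by Zorn's lemma there is a graded
ideal which is maximal among those with quotient nonzero in every degree. As
$\Hom(\one,-)$ is exact, we may pass to the quotient. Then every nonzero graded
ideal contains $R_n$ for all large $n$. Call a map of graded modules {\it almost
onto} if it is onto in all large degrees.

Choose a simple object $Y$ and nonzero morphisms $f_i:Y\to R_{n_i}$ with
$n_1<n_2<\cdots$. Let $\phi_i:Y\otimes R\to R$ be the right module map extending
$f_i$, and put
$$\Phi_m=(\phi_1,\dots,\phi_m):Y\otimes R\to R\otimes\C^m,$$
where the $i$-th basis vector of $\C^m$ has degree $-n_i$. Each $\phi_i$ is
almost onto.

Suppose that $\Phi_m$ is almost onto. Applying it $m$ times gives an almost onto
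map
$$Y^{\otimes m}\otimes R\to R\otimes(\C^m)^{\otimes m},$$
whose components are multiplication by the products $f_{i_1}\cdots f_{i_m}$.
Since $R$ is commutative, this map intertwines the action of $B_m$ on
$Y^{\otimes m}$ with the permutation action of $S_m$ on $(\C^m)^{\otimes m}$. So
an element of $\C B_m$ which kills $Y^{\otimes m}$ also kills $(\C^m)^{\otimes
m}$. But $\C S_m$ acts faithfully on the latter, whence
$$m!\le\dim\End(Y^{\otimes m})\le\FP(Y)^{2m}.$$
This fails for large $m$.

Let $m\ge2$ be least such that $\Phi_m$ is not almost onto. The graded ideal
$\phi_m(\ker\Phi_{m-1})$ is zero, for otherwise it would contain all large
degrees and $\Phi_m$ would be almost onto. So $\phi_m$ factors through the image
of $\Phi_{m-1}$, which contains $R_{\ge N}\otimes\C^{m-1}$ for some $N$.
Restricting to a suitable coordinate, we get a nonzero module map $u:R_{\ge
N}\to R$ of degree $e=n_m-n_i>0$. Its image is a nonzero ideal, so $u:R_n\to
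R_{n+e}$ is onto for large $n$. Lengths cannot decrease forever, so it is an
isomorphism for large $n$.

Take a large multiple $t$ of $e$ and put $w=u^{t/e}$. By commutativity $w$ is a
left as well as a right module map. Hence
$$w^{-1}\circ\mu:R_t\otimes R_t\to R_{2t}\to R_t$$
is an associative multiplication on $R_t$, and it is onto. Adjoin a unit to
obtain an algebra $T=\one\oplus R_t$. The ideal $R_t$ is nonzero and equal to its
square, so its image in $T/J$ is nonzero. This image is a product of some of the
simple factors of $T/J$, so it contains a copy of $\one$. $\hs$

\begin{lemma}\label{fg}
The commutative ring $S=\Hom(\one,R)$ is a finitely generated $\C$-algebra, and
$\Hom(Y,R)$ is a finitely generated $S$-module for every $Y\in\cB$.
\end{lemma}

{\bf Proof:} Let $S_+$ be the part of $S$ of positive degree. The algebra
$R/S_+R$ contains no copy of $\one$ in positive degree. By Lemma~\ref{null} it
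vanishes in some degree $N$. As $R_N$ has finite length, there are homogeneous
$s_1,\dots,s_a\in S_+$ with $R_N\subset\sum s_iR$, and then $R_{\ge
N}\subset\sum s_iR$. By induction on the degree, $\Hom(Y,R)$ is generated over
$\C[s_1,\dots,s_a]$ by its elements of degree less than $N$. This applies in
particular to $Y=\one$. $\hs$

\medskip
{\bf Proof of Theorem~\ref{invariants}:} First let $\chi=1$. Let $R_n$ be the
largest quotient of $Z^{\otimes n}$ on which $B_n$ acts trivially. Then
$R=\bigoplus R_n$ is a quotient of the tensor algebra of $Z$. It is commutative
because $c_{Z^{\otimes a},Z^{\otimes b}}$ is the image of a braid. The invariant
morphisms $Z^{\otimes n}\to Y$ are the elements of $\Hom(R_n,Y)$, so the
polynomial bound follows from Lemma~\ref{fg}.

Consider the algebras $T=R/{\mathfrak p}^NR$, where $N\ge1$ and ${\mathfrak p}\ne
S_+$ is a maximal ideal of $S$. They lie in $\cB$ by Lemma~\ref{fg}. Let $U$ be
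simple. By Krull's intersection theorem, an element of $\Hom(U,R)$ which dies in
every such $T$ is supported at $S_+$. Such elements form a finite-dimensional
space. So for large $n$, the object $R_n$ embeds in a finite direct sum of
algebras $T$. Since $\cB$ is semisimple, $\varphi$ is a sum of morphisms of the
form
\begin{equation}\label{throughT}
Z^{\otimes n}\xrightarrow{f^{\otimes n}}T^{\otimes n}\xrightarrow{\ \mu\ }T\to Y,
\end{equation}
where $f:Z=R_1\to T$ is the natural map.

Put $A=T/J$. It is commutative and separable. The ring $\Hom(\one,A)$ is a
reduced quotient of $S/{\mathfrak p}^N$, so $A$ is connected. The composite $Z\to
T\to A$ is nonzero, since otherwise $S_+\subset{\mathfrak p}$.

The surjection $T\to A$ splits as a map of algebras, by the usual proof of
Wedderburn's theorem. Namely, one lifts successively modulo the powers of $J$.
At each step the failure of a section to be multiplicative is a Hochschild
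$2$-cocycle, and it is a coboundary because $A$ is separable. So $T$ is an
$A$-module, and it is local because $T$ is commutative. Therefore $f$ factors
through $Z^A$. The multiplication $\mu$ factors through $T^{\otimes_An}$, so
(\ref{throughT}) factors through $\pi_A^n$.

In general, if $\varphi\ne0$ then $\chi$ is one of the finitely many eigenvalues
of $c_{Z,Z}$. These are roots of unity [Et]. Let $\cP$ be a pointed braided
fusion category generated by an invertible object $g$ with $c_{g,g}=\chi^{-1}$.
Then $\varphi\boxtimes\mathrm{id}$ is an invariant morphism out of $(Z\boxtimes
g)^{\otimes n}$ in $\cB\boxtimes\cP$. Apply the first case, and replace each
resulting algebra $A'$ by its largest subobject $A$ in $\cB$. The corresponding
term factors through $\pi_A^n$. Since $\Hom(Z\boxtimes g,A')\ne0$, the module
$Z\otimes A'$ has the invertible summand $g^*\otimes A'$. By (E3), $Z\otimes A$
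has an invertible summand. $\hs$

\section{Fusion category representations of braid groups}

Let $X$ generate the braided fusion category $\cC$, and suppose $d=\FP(X)>1$. By
the Perron--Frobenius theorem, for large $n$ the dimension of $V_n(Y)$ is either
zero or between two constant multiples of $d^n$, according to the residue of $n$
modulo a fixed period.

The representations $V_n(Y)$ are semisimple. This is clear if $\cC$ is unitary
or if the image is finite, and these are the only cases needed for Theorems 0.1
and 0.3. For an arbitrary braided fusion category it is a theorem of Godfard
[Go]. We call the irreducible constituents of the $V_n(Y)$ the {\it sectors} of
$(\cC,X)$.

\begin{definition}
A sector of $(\cC,X)$ is \emph{condensed} if, for some connected \'etale algebra
$A\ne\one$ in $\cC$, it is isomorphic to a constituent of the representation of
$B_n$ attached to the object $X^A$ of $\cC_A^0$. Otherwise it is \emph{regular}.
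We write $V_n^\reg(Y)$ for the sum of the regular sectors in $V_n(Y)$.
\end{definition}

The dual of $V_n(Y)$ is $\Hom(X^{\otimes n},Y)$. Taking dual objects identifies
it with the representation $\Hom(Y^*,X^{*\otimes n})$ attached to
$(\cC^\rev,X^*)$, up to the inner automorphism $\sigma_i\mapsto\sigma_{n-i}$. The
categories $\cC$ and $\cC^\rev$ have the same \'etale algebras and local modules,
and $(X^*)^A\cong(X^A)^*$. So the regular sectors of $(\cC^\rev,X^*)$ are the
duals of those of $(\cC,X)$.

\begin{proposition}\label{size}
If the M\"uger center of $\cC$ is $\Vect$ or $\sVect$, then $V_n^\reg(Y)$ has
codimension $O(\delta^n)$ in $V_n(Y)$ for some $\delta<d$.
\end{proposition}

{\bf Proof:} A connected \'etale algebra $A\ne\one$ does not lie in the M\"uger
center, so it does not centralize $X$. By (E2), the dimension of $X^A$ in $\cC_A$
is less than $d$. By (E4), the sum of the dimensions of the distinct condensed
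sectors is $O(\delta_0^n)$ with $\delta_0<d$. Their multiplicities are bounded by
a polynomial in $n$, because Theorem~\ref{invariants}, applied to $X\boxtimes
X^*\in\cC\boxtimes\cC^\rev$, bounds $\dim\End_{B_n}V_n(Y)$. $\hs$

\medskip
The adjoint subcategory $\cC_\ad$ is generated by the objects $U\otimes U^*$ with
$U$ simple, and $\cC$ is a graded extension of it. We shall use three facts.

\smallskip
(F1) The class of weakly group-theoretical categories contains all pointed and
all symmetric fusion categories. It is closed under graded extensions,
equivariantizations, Deligne products, centers, fusion subcategories and images
of tensor functors [ENO2, Proposition 4.1].

(F2) Every invertible object of $\cC$ centralizes $\cC_\ad$, since its double
braiding with a simple object is a scalar.

(F3) If $\psi$ generates a copy of $\sVect$ in the M\"uger center of a braided
fusion category, then $\psi\otimes U\not\cong U$ for every simple $U$ [ENO2,
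Proposition 2.6].

\begin{definition}
The pair $(\cC,X)$ is \emph{quasi-simple} if

(1) $\cC$ is not weakly group-theoretical, and every fusion subcategory of $\cC$
is pointed or contains $\cC_\ad$;

(2) $X$ is simple and generates $\cC$, and $g\otimes X\not\cong X$ for every
invertible object $g\ne\one$ of $\cC$.
\end{definition}

In this case $\cC_\ad$ is not weakly group-theoretical, and all its proper fusion
subcategories are pointed. Sawin [Sa] proved that at level $\ne2$ every fusion
subcategory of a unitary quantum group category is pointed or is the centralizer
of a pointed one. With (F2), this gives the examples in the introduction.

\section{Duality of regular sectors}

In this section $(\cC,X)$ is quasi-simple, and $B_n'=[B_n,B_n]$. We show that all
invariants of tensor products of regular sectors come from dualities between
pairs of them.

\begin{thm}\label{wick}
Fix $s\ge1$, and let $n$ be sufficiently large. Let each of $W_1,\dots,W_s$ be a
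regular sector or the dual of one. Then every $B_n'$-invariant linear form on
$W_1\otimes\cdots\otimes W_s$ is a sum of products $\prod\beta_{ij}$, where the
pairs $\{i,j\}$ partition $\{1,\dots,s\}$ and $\beta_{ij}$ is a $B_n'$-invariant
form on $W_i\otimes W_j$. Moreover, for regular sectors $W$ and $W'$:

(a) every $B_n'$-invariant form on $W\otimes W'^*$ is $B_n$-invariant;

(b) if $W\otimes W'$ has a nonzero $B_n'$-invariant form, there is a braided
equivalence $\cC_\ad\to\cC_\ad^\rev$ which fixes the object $X\otimes X^*$.
\end{thm}

For $1\le i\le s$, let $(\cC_i,X_i)$ be either $(\cC,X)$ or $(\cC^\rev,X^*)$. Put
$$\cB=\cC_1\boxtimes\cdots\boxtimes\cC_s,\qquad Z=X_1\boxtimes\cdots\boxtimes X_s.$$
Let $A$ be a connected \'etale algebra in $\cB$. For $I\subset\{1,\dots,s\}$, let
$\cC_I$ and $Z_I$ be the products over $I$, and let $A_I$ be the largest
subobject of $A$ in $\cC_I$. In the next two lemmas we assume that
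\begin{equation}\label{star}
A_i=\one\text{ for all }i,\text{ and }F(Z)\text{ has an invertible summand }g.
\end{equation}
By (E1), $F$ is then fully faithful on each $\cC_i$. We work in $\cM=\cB_A$ and
omit tensor signs there. Put $x_i=F(X_i)$, and let $\cD_i$ be the image of
$(\cC_i)_\ad$. The objects of $F(\cB)$ are central in $\cM$, and the images of
distinct factors $\cC_i$ centralize one another in $\cZ(\cM)$.

\begin{lemma}\label{match}
For each $i$ there is exactly one $j\ne i$ with $\cD_i=\cD_j$. The braidings on
this category which come from $\cC_i$ and $\cC_j$ are reverse to one another.
\end{lemma}

{\bf Proof:} Suppose $\cD_i=\cD_j$ with $i\ne j$. The assertion about braidings
holds because the two factors centralize one another and half-braidings are
natural. If a third $\cD_l$ were equal to these, each of the three braidings
would be the reverse of the other two. Then $\cC_\ad$ would be symmetric,
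contrary to (F1). It remains to show that $j$ exists.

By (\ref{star}), $x_i^*$ is a summand of $g^*\prod_{j\ne i}x_j$. So every simple
object $y$ of $F(\cC_i)$ is a summand of some $g^aF(U)$, where $a\in\Z$ and $U$ is
a simple object of the product of the other factors. Then $yy^*$ is a summand of
$F(U\otimes U^*)$. Hence $\cD_i\subset\bigvee_{j\in J}\cD_j$ for some set $J$ not
containing $i$. Take $J$ minimal. It is not empty. If $J=\{j\}$, then $\cD_i$ is
a non-pointed subcategory of $\cD_j$, so $\cD_i=\cD_j$.

Suppose that $|J|\ge2$. Choose $j\in J$, and put $\cN_1=\cD_j$ and
$\cN_2=\bigvee_{l\in J\setminus\{j\}}\cD_l$. By minimality, $\cD_i\cap\cN_1$ and
$\cD_i\cap\cN_2$ are proper in $\cD_i$, and $\cI=\cN_1\cap\cN_2$ is proper in
$\cD_j$. So all three are pointed. By (F2), $\cI$ lies in the M\"uger center of
$\cD_j$. Let $\cI_0\subset\cI$ be its maximal Tannakian subcategory, which has
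index at most $2$. Regard $\cI_0$ as a subcategory of $\cZ(\cM)$ by way of
$\cC_j$, and let $\Phi:\cM\to\bar\cM$ be the de-equivariantization. Thus
\begin{equation}\label{deq}
\Hom(\Phi y,\Phi y')=\bigoplus_{h}\Hom(y,hy'),
\end{equation}
where $h$ runs over the simple objects of $\cI_0$. Let $\bar\cN_1$, $\bar\cN_2$
and $\bar\cD$ be the fusion subcategories generated by the images of $\cN_1$,
$\cN_2$ and $\cD_i$. Since $\cN_1$ centralizes $\cI_0$, the category $\bar\cN_1$
is braided and its objects are central in $\bar\cM$.

Both $\cN_1$ and $\cN_2$ contain $\cI_0$. So (\ref{deq}) shows that
$\bar\cD\cap\bar\cN_1$ and $\bar\cD\cap\bar\cN_2$ are pointed. It also shows that
$\bar\cN_1\cap\bar\cN_2$ is the image of $\cI$. This is either $\Vect$ or a copy
of $\sVect$ in the M\"uger center of $\bar\cN_1$. For simple objects
$a\in\bar\cN_1$ and $b\in\bar\cN_2$, (F3) now gives
$$\dim\End(ab)=\dim\Hom(a^*a,bb^*)=1.$$
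Hence every simple object of $\bar\cN_1\vee\bar\cN_2$ has the form $ab$.

Let $y=ab$ be a simple object of $\bar\cD$. Then $yy^*\cong(aa^*)(bb^*)$ contains
$aa^*$ and $bb^*$. These therefore lie in $\bar\cD\cap\bar\cN_1$ and
$\bar\cD\cap\bar\cN_2$, so $yy^*$ is a sum of invertible objects. Thus
$\bar\cD_\ad$ is pointed. But $\cD_i\vee\cI_0$ is an equivariantization of
$\bar\cD$. By (F1), $\cD_i$ is weakly group-theoretical, a contradiction. $\hs$

\begin{lemma}\label{local}
Suppose $\cD_i=\cD_j$ with $i\ne j$, and let $L=(Z_{ij})^{A_{ij}}$. If $L\ne0$,
then $L$ is invertible and $x_j\cong x_i^*L$. If in addition $(\cC_i,X_i)=(\cC,X)$
and $(\cC_j,X_j)=(\cC^\rev,X^*)$, then $c_{L,L}=1$.
\end{lemma}

{\bf Proof:} By (E3), we may compute in the category of $A_{ij}$-modules in
$\cC_{ij}$, which we now call $\cM$. Let $m$ be a simple local summand of
$x_ix_j$. Then $mm^*$ is local and lies in $\cD_i\vee\cD_j=\cD_i$. So each simple
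summand of $mm^*$ is $F(U)$ for some $U\in(\cC_i)_\ad$, and $U$ centralizes
$A_{ij}$ by (E2).

Since $\cD_i=\cD_j$, for each simple $U'\in(\cC_i)_\ad$ there is a simple
$U''\in\cC_j$ with $U'\boxtimes U''\subset A_{ij}$. Hence $U$ lies in the M\"uger
center of $(\cC_i)_\ad$. This is a proper subcategory, so $U$ is invertible. Thus
$mm^*$ is a sum of invertible objects. The only invertible summand of $x_ix_i^*$
is $\one$, so
$$\dim\End(x_i^*m)=\dim\Hom(x_ix_i^*,mm^*)=1.$$
As $x_i^*m$ contains $x_j$, we get $x_i^*m\cong x_j$. Since $x_i$ and $x_j$ have
the same dimension, $m$ is invertible, and it occurs just once in $x_ix_j$. If
$m'$ is another simple local summand, then $x_i^*m\cong x_i^*m'$. So $mm'^*$ is an
invertible summand of $x_ix_i^*$, and $m'\cong m$. This proves the first
assertion.

For an object $y$ of a braided category, consider the scalar
$$h(y)=\mathrm{ev}_y\circ c_{y,y^*}\circ\mathrm{coev}_y,$$
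and let $h'(y)$ be the same scalar for the reverse braiding. It is nonzero if $y$
is simple, and it equals $c_{y,y}^{-1}$ if $y$ is invertible. It is multiplicative
on objects which centralize one another. Lift $L$ to $\cZ(\cM)$ as in (E2). The
objects $L^*x_i$ and $x_j^*$ of $\cZ(\cM)$ centralize one another, and they have
the same underlying object in $\cM$. So $h(L^*x_i)=h'(x_j^*)$. Now $x_j^*$ is the
image of the object $X$ of $\cC^\rev$. Computing $h(X)$ in $\cC$, we obtain
$$h(L^*)\,h(X)=h(L^*x_i)=h'(x_j^*)=h(X).$$
Therefore $h(L^*)=1$ and $c_{L,L}=1$. $\hs$

\medskip
{\bf Proof of Theorem~\ref{wick}:} Choose the pairs $(\cC_i,X_i)$ and simple
objects $Y_i$ so that $W_i$ is a regular summand of $V_i=\Hom(Y_i,X_i^{\otimes
n})$. Put $Y=Y_1\boxtimes\cdots\boxtimes Y_s$, and define $Y_I$ likewise. Linear
forms on $V_1\otimes\cdots\otimes V_s$ are the same as morphisms $Z^{\otimes
n}\to Y$. Extend the given form by zero on invariant complements to the $W_i$. It
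is a sum of forms on which $B_n$ acts by characters. By
Theorem~\ref{invariants}, it is then a sum of forms $\varphi$, each factoring
through some $\pi_A^n$ for which $F(Z)$ has an invertible summand.

Such a $\varphi$ factors through $\pi^n_{A_I}$ for every $I$. In other words, it
vanishes on $\ker p_I\otimes\bigotimes_{i\notin I}V_i$, where
$$p_I:\bigotimes_{i\in I}V_i\to
\Hom\bigl(Y_I,(Z_I^{A_I})^{\otimes_{A_I}n}\bigr)$$
is the natural equivariant map. If $A_i\ne\one$ for some $i$, then $p_i$ kills the
regular sector $W_i$, and $\varphi$ contributes nothing. Otherwise (\ref{star})
holds, and Lemma~\ref{match} partitions $\{1,\dots,s\}$ into pairs $\{i,j\}$. The
form $\varphi$ factors through the tensor product of the maps $p_{ij}$. By
Lemma~\ref{local}, $B_n$ acts by scalars on the target of $p_{ij}$. This proves
the main assertion.

Now take $s=2$. In case (a) the scalars are trivial by Lemma~\ref{local}. In case
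(b) both factors are $(\cC,X)$, and $L\ne0$ for some $A$. The equality
$\cD_1=\cD_2$ gives an equivalence which reverses the braiding, and
$x_2x_2^*\cong x_1^*x_1$ because $x_2\cong x_1^*L$. $\hs$

\medskip
Let $K$ be the group of isomorphism classes of braided autoequivalences $\gamma$
of $\cC$ with $\gamma(X)\cong X$.

\begin{proposition}\label{count}
For large $n$ and simple $Y$, $Y'$,
$$\dim\Hom_{B_n}\bigl(V_n^\reg(Y),V_n^\reg(Y')\bigr)\le
\#\{\gamma\in K\mid\gamma(Y)\cong Y'\}.$$
\end{proposition}

{\bf Proof:} Repeat the last proof with $\cB=\cC\boxtimes\cC^\rev$ and $\chi=1$.
Only algebras with $A_1=A_2=\one$ and $\Hom(Z,A)\ne0$ contribute. For these
$x_2\cong x_1^*$, so $\cC_1$ and $\cC_2$ have the same image under $F$. Comparing
the two embeddings gives an element $\gamma\in K$, which determines $A$ up to
isomorphism [DNO, Theorem 3.6]. By Lemma~\ref{local}, $Z^A$ is the unit module
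$A$. So the forms which factor through $\pi_A^n$ are a quotient of
$\Hom(A,Y\boxtimes Y'^*)$. This space has dimension $1$ if $\gamma(Y)\cong Y'$,
and dimension $0$ otherwise. $\hs$

\section{Closed images of regular sectors}

For an irreducible $B_n'$-module $W$, let $\cG_W$ be $GL(W)$ if $W$ is not
self-dual. Otherwise let it be $O(W)$ or $Sp(W)$, the isometry group of the
invariant bilinear form. Put $G_W=[\cG_W,\cG_W]$.

\begin{thm}\label{main}
Let $(\cC,X)$ be quasi-simple and $n$ sufficiently large.

(1) Every regular sector has dimension at least $n-2$ and is irreducible under
$B_n'$. Non-isomorphic regular sectors remain non-isomorphic under $B_n'$.

(2) Let $W$ run over the regular sectors, up to isomorphism and duality of
$B_n'$-modules. The Zariski closure of the image of $B_n'$ in $\prod GL(W)$ is
$\prod G_W$. If $\cC$ is unitary, the closure in the usual topology is
$\prod(G_W\cap U(W))$.

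(3) If no braided equivalence $\cC_\ad\to\cC_\ad^\rev$ fixes $X\otimes X^*$, then
no regular sector is dual under $B_n'$ to itself or to another, and $G_W=SL(W)$
for all $W$.

(4) If $K$ is trivial, the nonzero representations $V_n^\reg(Y)$ are irreducible
and pairwise non-isomorphic.
\end{thm}

With Proposition~\ref{size}, this contains Theorem 0.2. We use the following
result of Guralnick and Tiep [GT, Theorem 1.4]. Let $\dim W>6$, let $\cG$ be
$GL(W)$, $O(W)$ or $Sp(W)$, and let $G\subset\cG$ be a closed subgroup with
reductive identity component. If $\End_G(W^{\otimes4})=\End_\cG(W^{\otimes4})$,
then $G\supset[\cG,\cG]$.

\medskip
{\bf Proof:} By Theorem~\ref{wick} with $s=1$, no regular sector is
one-dimensional. For $n\ge7$, an irreducible representation of $B_n$ of dimension
greater than $1$ has dimension at least $n-2$ [Fo]. The rest of (1) is
Theorem~\ref{wick}(a). Part (3) follows from Theorem~\ref{wick}(b), and (4) from
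Proposition~\ref{count}.

For (2), let $G\subset\cG_W$ be the Zariski closure of $B_n'$ on a single regular
sector $W$. It is reductive because it acts irreducibly. By Theorem~\ref{wick}
with $s=8$, the $G$-invariant forms on $W^{\otimes4}\otimes W^{*\otimes4}$ are
spanned by products of invariant bilinear forms. By Schur's lemma these bilinear
forms are $\cG_W$-invariant. So $G\supset G_W$ by [GT]. Since $B_n'$ is perfect
for $n\ge5$, we have $G=G_W$.

Let $\mathfrak h$ be the Lie algebra of the closure in the product. It maps onto
each of the simple Lie algebras ${\mathfrak g}_W$. By Goursat's lemma, either it
is their whole product, or its image in some ${\mathfrak g}_W\times{\mathfrak
g}_{W'}$ is the graph of an isomorphism. In dimension greater than $8$, the
standard representation of a classical Lie algebra is, up to duality, its only
nontrivial irreducible representation of least dimension. So in the second case
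$W'$ is isomorphic to $W$ or $W^*$ as an $\mathfrak h$-module. The line of such
isomorphisms is a representation of the perfect group $B_n'$, hence is trivial.
This contradicts the choice of $W$ and $W'$.

Finally, a compact subgroup of $\prod U(W)$ is the intersection of its Zariski
closure with $\prod U(W)$. $\hs$

\section{Finite images and universality}

We now reduce the general case to the quasi-simple one.

\begin{lemma}\label{reduce}
Let $X$ generate a braided fusion category $\cC$ which is not weakly
group-theoretical. Then there is a connected \'etale algebra $A\in\cC_\ad$ and a
quasi-simple pair $(\tilde\cC,\tilde X)$, where $\tilde\cC$ is a fusion
subcategory of $(\cC_\ad)_A^0$ with M\"uger center $\Vect$ or $\sVect$.
\end{lemma}

{\bf Proof:} Consider all fusion subcategories of all the categories
$(\cC_\ad)_A^0$. This class is closed under passing to fusion subcategories and to
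local modules [DMNO]. It contains $\cC_\ad$, which is not weakly
group-theoretical. Among its members which are not weakly group-theoretical,
choose $\tilde\cC$ of least dimension.

Suppose $\tilde\cC$ contains a nontrivial Tannakian subcategory, with regular
algebra $A'$. Then $\tilde\cC$ is an equivariantization of a graded extension of
$\tilde\cC_{A'}^0$ [DGNO, \S4]. This contradicts minimality and (F1). So by [De],
every symmetric subcategory of $\tilde\cC$ is $\Vect$ or $\sVect$. In particular
this holds for the M\"uger center $\cE$. Minimality also gives
$\tilde\cC=\tilde\cC_\ad$, so by (F2) every invertible object lies in $\cE$.

Suppose $\cN\subset\tilde\cC$ is proper and not pointed. Then $\cN$ is weakly
group-theoretical. So is $\cN\vee\cE$, which is an image of $\cN\boxtimes\cE$. We
may therefore assume $\cN\supset\cE$. Let $\cN'$ be the centralizer of $\cN$. The
category $\cN\cap\cN'$ is symmetric, hence pointed, hence equal to $\cE$. The
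dimension formulas of [DGNO, \S3] give
$$\FP(\cN\vee\cN')=\frac{\FP(\cN)\FP(\cN')}{\FP(\cE)}=\FP(\tilde\cC).$$
So $\tilde\cC$ is an image of $\cN\boxtimes\cN'$. But $\cN'$ is proper because
$\cN\not\subset\cE$, so it too is weakly group-theoretical. This contradicts (F1).

Thus all proper fusion subcategories of $\tilde\cC$ are pointed. Let $\tilde X$ be
any non-invertible simple object. It generates $\tilde\cC$, and by (F3) it is
fixed by no nontrivial invertible object. $\hs$

\medskip
Let $U\in\cC_\ad$ be the object underlying $\tilde X$. The period of $X$ defines a
cyclic grading of $\cC$, whose trivial component contains $\cC_\ad$. By the
Perron--Frobenius theorem, $U$ is a summand of $X^{\otimes a}$ for some $a$. Let
$B_n$ act on $X^{\otimes an}$ by replacing each strand with $a$ parallel strands.
Then
\begin{equation}\label{cable}
\tilde X^{\otimes_An}\text{ is a $B_n$-equivariant quotient of }X^{\otimes an}.
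\end{equation}

{\bf Proof of Theorem 0.1(1):} If $\cC$ is weakly group-theoretical, the images
are finite by [GN]. Suppose that it is not, and that all the images are finite. By
(\ref{cable}), the representations attached to $(\tilde\cC,\tilde X)$ have finite
image. By Proposition~\ref{size} they have regular sectors for large $n$. This
contradicts Theorem~\ref{main}(2). $\hs$

\begin{definition}
An object $X$ of a unitary braided fusion category is \emph{universal} if there is
an integer $M$ and there are isometric embeddings
$$\iota_l:(\C^2)^{\otimes l}\to\Hom(\one,X^{\otimes lM}),\qquad l\ge2,$$
with the following property. For each $u\in SU(4)$ and $\epsilon>0$ there is a
braid $b\in B_{2M}$ such that
$$\|\rho_{lM}(b_i)\,\iota_l-\iota_l\,u_i\|<\epsilon\qquad\text{for all }1\le i<l.$$
Here $b_i$ is $b$ applied to the $i$-th and $(i+1)$-st blocks of $M$ strands, and
$u_i$ is $u$ applied to the $i$-th and $(i+1)$-st qubits.
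\end{definition}

The definition concerns gates only. The code states need not be products of states
of the separate blocks.

\medskip
{\bf Proof of Theorem 0.1(2):} A connected \'etale algebra in a unitary category
is isomorphic to a Q-system [CGGH], so $\tilde\cC$ is unitary. Put $\tilde
V_n=\Hom_A(A,\tilde X^{\otimes_An})$. By (\ref{cable}) and unitarity, $\tilde V_n$
embeds isometrically and $B_n$-equivariantly in $\Hom(\one,X^{\otimes an})$. So it
suffices to show that $\tilde X$ is universal.

By Proposition~\ref{size}, we can choose $m$ as large as we like so that $\tilde
V_m$ contains a regular sector $W$. Choose a two-dimensional subspace $Q\subset
W$. If $W$ has an invariant bilinear form $\beta$ under $B_m'$, choose $Q$
isotropic for $\beta$. Let $\iota_l$ be the inclusion $Q^{\otimes l}\subset\tilde
V_m^{\otimes l}\subset\tilde V_{lm}$. It is enough to show that every $u\in
SU(Q\otimes Q)$ is the restriction to $Q\otimes Q$ of an element of the closed
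image of $B_{2m}$.

The space $\Omega=W\otimes W$ is an irreducible module for $\Gamma=B_m'\times
B_m'\subset B_{2m}'$. It lies in $\tilde V_{2m}^\reg$. Indeed, all constituents of
the restriction to $B_m$ of a condensed sector are condensed, so $\Omega$ projects
to zero in such a sector.

Write $u=\exp h$ with $h\in{\mathfrak{su}}(Q\otimes Q)$, and extend $h$ by zero on
the orthogonal complement of $Q\otimes Q$ in $\Omega$. Choose $\xi_0\in\C\Gamma$
which acts as $h$ on $\Omega$, and as zero on every irreducible $\Gamma$-module
not isomorphic to $\Omega$ that occurs in $\tilde V_{2m}$ or its dual. Let $\tau$
be the linear extension of $\gamma\mapsto\gamma^{-1}$, and put
$\xi=\xi_0-\tau(\xi_0)$.

On each regular sector in $\tilde V_{2m}$, the element $\xi$ is traceless and
skew-Hermitian. Since $\tau(\xi)=-\xi$, it is also skew with respect to every
$B_{2m}'$-invariant pairing between sectors. By Theorem~\ref{main}(2), $\exp\xi$
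lies in the closed image of $B_{2m}'$ on $\tilde V^\reg_{2m}$.

If $\Omega$ is not self-dual, $\tau(\xi_0)$ acts on it as zero. If it is
self-dual, $\tau(\xi_0)$ acts as the adjoint of $h$ for $\beta\otimes\beta$. This
adjoint kills $Q\otimes Q$, because the image of $h$ lies in the isotropic space
$Q\otimes Q$. In either case $\exp\xi$ restricts to $u$. $\hs$

\section{Colored Jones representations}

In this section we prove Theorem 0.3. Put $k=r-2$. Let $\cS$ be the $SU(2)$
category at level $k$, and let $\cS_0=\cS_\ad$ be its even part. The twist of
$X_a$ is $\theta_a=e^{2\pi ia(a+2)/4r}$, so $\theta_{k-a}=i^{k-2a}\theta_a$. The
only other simple object with the dimension of $X_a$ is $X_{k-a}=X_k\otimes X_a$.
A non-invertible $X_a$ has $X_2\subset X_a\otimes X_a$, so it generates $\cS_0$ or
$\cS$. Since $\FP X_2=1+2\cos(2\pi/r)$ is irrational, $\cS_0$ is not weakly
integral.

By [KO] (see also [DMNO]), the connected \'etale algebras $A\ne\one$ in $\cS$ are
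as follows.

\smallskip
(D) $4\mid k$ and $A=X_0+X_k$. The local modules involve only even $X_a$.

(E$_6$) $k=10$ and $A=X_0+X_6$. The other simple local modules are $X_3+X_7$ and
$X_4+X_{10}$.

(E$_8$) $k=28$ and $A=X_0+X_{10}+X_{18}+X_{28}$. The other simple local module is
$X_6+X_{12}+X_{16}+X_{22}$.

\smallskip
Note that $X^A\ne0$ exactly when $X$ occurs in a local module. Assume first that
$2j\ne k$ and that $(r,j)$ is not in the table.

\medskip
{\bf Case 1: $j$ is odd or $4\nmid k$.} The category $\cC$ generated by $X$ is
$\cS$ or $\cS_0$, and $(\cC,X)$ is quasi-simple. The list shows that $X^A=0$ for
all $A\ne\one$, so every sector is regular.

The group $K$ is trivial. If $j$ is odd, an autoequivalence of $\cS$ which moves
$X_1$ sends $X_a$ to $X_{k-a}$ for all odd $a$, so it moves $X$. If $j$ is even, a
braided autoequivalence of $\cS_0$ fixes $X_2$, because $X_{k-2}$ is odd or has
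twist $-\theta_2$. Now $\cS$ is generated by the cup and cap on $X_1$, and $\cS_0$
by the trivalent vertex on $X_2$, which determines the cup and cap. An
autoequivalence fixing the generating object multiplies the cup, respectively the
vertex, by a scalar. This scalar can be absorbed in a natural isomorphism.

A braided equivalence $\cS_0\to\cS_0^\rev$ sends $X_2$ to $X_2$ or $X_{k-2}$, so
$\theta_2^{-1}=\pm\theta_2$. As $\theta_2=e^{4\pi i/r}$, this forces $r=8$, and
then $X_2\mapsto X_4$. If the equivalence fixes $X\otimes X$, then $X_4\subset
X\otimes X$ and $j\in\{2,3,4\}$. These cases are excluded. So parts (2), (3) and
(4) of Theorem~\ref{main} give the result.

\medskip
{\bf Case 2: $j$ is even and $4\mid k$.} Our assumptions force $k\ge12$. Let
$\bar\cC=\cS_A^0$ with $A=X_0+X_k$. Its simple objects are the free modules $\bar
X_a\cong\bar X_{k-a}$, for even $a<k/2$, and the two summands $X^\pm$ of $\bar
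X_{k/2}$. The object $\bar X_2$ generates $\bar\cC$ and lies in $\bar
X_a\otimes\bar X_a$ for $0<a<k/2$. Also $X^\pm\otimes(X^\pm)^*$ contains $\bar
X_4$, by the fusion rules of type $D$. So $\bar\cC$ has no proper nontrivial fusion
subcategory, and $(\bar\cC,\bar X_j)$ is quasi-simple. Its representations are
\begin{equation}\label{fold}
\bar V_n(\bar X_a)=V_n(X_a)\oplus V_n(X_{k-a}),\qquad
\bar V_n(X^\pm)=V_n(X_{k/2}).
\end{equation}
A nontrivial connected \'etale algebra in $\bar\cC$ is one in $\cS$ which properly
contains $A$. Only (E$_8$) occurs, so every sector is regular.

By [EM], the braided autoequivalences of $\bar\cC$ form a group of order $2$ which
interchanges $X^+$ and $X^-$, unless $k=16$. In that case they form the group of
all permutations of $\bar X_2$, $X^+$, $X^-$, and our assumptions give $\bar
X_j=\bar X_2$. So $K$ has order $2$ in all cases. Proposition~\ref{count} and
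(\ref{fold}) now show that the $V_n(X_a)$, $a$ even, are irreducible and pairwise
non-isomorphic. The multiplicative central charge $e^{2\pi i\cdot3k/8r}$ of
$\bar\cC$ is not real, so $\bar\cC\not\simeq\bar\cC^\rev$. Parts (2) and (3) of
Theorem~\ref{main} give the result.

\medskip
{\bf The exceptions.} It remains to see that density fails for large $n$ in each
excluded case.

If $2j=k$, then $X_k\otimes X\cong X$. Let $\eta\in\End(X\otimes X)$ be given by an
$X_k$-line joining the two strands. It is not a scalar, since after rotation it
factors through $X_k$ while the identity factors through $\one$. So it is not a
scalar on any nonzero $V_n(Y)$. As $X_k$ is invertible, the line passes through
other strands at the cost of a scalar. Hence $\eta$ has finitely many conjugates
under $B_n$ up to scalars, and the closed image cannot contain $SU(V_n(Y))$.

If $r=12$ or $30$, then $X^A\ne0$ for the algebra (E$_6$) or (E$_8$), which does
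not centralize $X$. The nonzero map $\pi_A^n$ gives some $V_n(Y)$ a nonzero
quotient of dimension $O(\delta^n)$ with $\delta<d$. So this $V_n(Y)$ is reducible.

If $r=18$, every autoequivalence of $\bar\cC$ fixes $\bar X_j$, and one of them
sends $X^+$ to $\bar X_2$. By (\ref{fold}), $V_n(X_8)\cong V_n(X_2)\oplus
V_n(X_{14})$.

If $r=10$, then $\bar\cC$ is a product of two Fibonacci categories, and $\bar X_j$
is the product of their generators. So $V_n(X_0)\oplus V_n(X_8)$ is a tensor
product of two representations of dimension $O(d^{n/2})$. The closed image on it
has dimension $O(d^n)$, which is too small.

If $r=8$ and $j=2$, the generators satisfy the BMW relations with eigenvalues $q$,
$-q^{-1}$ and $-i$, where $q=e^{2\pi i/8}$. The anti-automorphism
$\sigma_i\mapsto-\sigma_i^{-1}$ preserves these relations and the Markov trace. So
it acts on the algebra spanned by $\rho_n(B_n)$, which is the quotient of the BMW
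algebra by the radical of the trace. Hence the dual of a sector is again a sector,
up to a character. The case $j=4$ differs from this one by a character, since
$X_4=X_6\otimes X_2$. $\hs$

\end{document}
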